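\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\title{Packing balls of arbitrary radii in dimension 8}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the $E_8$-lattice packing has the largest mean radius among all packings of $\R^8$ by balls of arbitrary sizes with a given number of balls per unit volume. As a consequence we find the asymptotic worst-case lengths of a minimum spanning tree and of a minimum perfect matching in the $8$-dimensional cube.
\end{abstract}

\section{Introduction}
A \emph{packing} is a collection of balls in $\R^d$ with disjoint interiors. We do not require the balls to be congruent. A packing is \emph{periodic} if it consists of the translates of finitely many balls by the vectors of a lattice $\Lambda$. We write $|\Lambda|$ for the covolume of $\Lambda$.

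Viazovska \cite{V} proved that packings of congruent balls in $\R^8$ have density at most $\pi^4/384$, the density of the $E_8$-lattice packing. Equivalently, a periodic packing with $n$ balls of radius $r$ per period satisfies
\begin{equation}\label{via}
r\le \tfrac1{\sqrt2}\,(|\Lambda|/n)^{1/8}.
\end{equation}
Her theorem has been carried over to dimension $24$ \cite{CKMRV1}, extended to energy minimization \cite{CKMRV2}, and supplemented by stability \cite{BRR} and uniqueness \cite{CCV} results. These works concern identical particles.

What remains of \eqref{via} when the radii differ? The density bound fails, because small balls fit into the holes. Following L.~Fejes T\'oth \cite[Chapter~III]{FT}, who considered such questions in the plane, one can ask instead for a bound on the mean radius. By \eqref{via}, the $k$-th largest radius is at most $(|\Lambda|/k)^{1/8}/\sqrt2$. Hence the mean radius is at most $8/7$ times the right-hand side of \eqref{via}. We know of no better published estimate. The closest work on unequal balls is that of de Laat, de Oliveira Filho and Vallentin \cite{LOV}, who obtained numerical density bounds for prescribed radii, and that of Bockhaus and Glazyrin \cite{BG}, who determined the average kissing numbers in dimensions $8$ and $24$.

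Our main result removes the factor $8/7$, with no restriction on the sizes of the balls.

\begin{theorem}\label{main}
Suppose that a packing in $\R^8$ consists of the translates of $n$ balls of radii $r_1,\dots,r_n$ by a lattice $\Lambda$. Then
$$\frac{r_1+\dots+r_n}{n}\le\frac1{\sqrt2}\Big(\frac{|\Lambda|}{n}\Big)^{1/8},$$
with equality if and only if the packing is similar to the $E_8$-lattice packing. In particular, the radii of $n$ non-overlapping balls in $[0,1]^8$ have sum at most $n^{7/8}/\sqrt2$.
\end{theorem}

Viazovska's theorem is the case $r_1=\dots=r_n$. It says that among $n$ points of the unit cube some two are within distance $(\sqrt2+o(1))n^{-1/8}$. Theorem~\ref{main} implies that \emph{all} the points can be connected, or paired off, by segments whose mean length obeys the same bound.

\begin{theorem}\label{trees}
Let $T_n$ be the largest possible length of a minimum spanning tree on $n$ points of $[0,1]^8$. For even $n$ let $M_n$ be the largest possible length of a minimum perfect matching. Then
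$$T_n=(\sqrt2+o(1))\,n^{7/8},\qquad M_n=\big(\tfrac1{\sqrt2}+o(1)\big)\,n^{7/8}.$$
\end{theorem}

These problems were studied by Few \cite{Few} and by Supowit, Reingold and Plaisted \cite{SRP}. Steele and Snyder \cite{SS} proved that the asymptotic constant for spanning trees exists in every dimension. To our knowledge, neither constant was previously known in any dimension $d\ge2$. We do not settle the corresponding problem for traveling salesman tours, and we do not determine which higher power means of the radii satisfy Theorem~\ref{main}.

Section~2 reduces Theorem~\ref{main} to the existence of a two-parameter family of auxiliary functions. Section~3 collects the facts on modular forms that we need. In Section~4 we construct the family and estimate the function that defines it. In Section~5 we verify the required sign condition, and in Section~6 we deduce Theorem~\ref{trees}. All new numerical inequalities can be checked with a pocket calculator.

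\section{Linear programming bounds}
We use the linear programming bound of Cohn and Elkies \cite{CE}, in the matrix-valued form introduced in \cite{LOV}. The Fourier transform is $\widehat f(\xi)=\int f(x)e^{-2\pi i x\cdot\xi}dx$. The main step is the following construction.

\begin{theorem}\label{kernel}
There are radial Schwartz functions $f_{a,b}=f_{b,a}:\R^8\to\R$, indexed by $a,b\in[\frac23,2]$, such that
\begin{gather}
f_{a,b}(x)\le0\quad\text{for }\ \|x\|^2\ge a+b+\frac45\,\frac{(a-b)^2}{a+b},\label{k1}\\
(a,b)\mapsto\widehat f_{a,b}(\xi)\ \text{ is a positive semidefinite kernel for every }\xi\in\R^8,\label{k2}\\
f_{a,a}(0)=a^{-4},\qquad \widehat f_{a,b}(0)=\frac{4ab}{(a+b)^2}.\label{k3}
\end{gather}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}, assuming Theorem~\ref{kernel}]
We rescale so that $|\Lambda|=n$ and put $\rho_j=\sqrt2\,r_j$. The inequality to be proved becomes
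\begin{equation}\label{goal}
\sum_j(8\rho_j-7)\le|\Lambda|.
\end{equation}

First we restrict the range of the radii. A ball with $\rho\ge1+\sqrt2$ contains $16$ non-overlapping balls with $\rho'=\rho/(1+\sqrt2)\ge1$, centered at the vertices of a cross-polytope. Replacing it by them increases the left-hand side of \eqref{goal}, since $16(8\rho'-7)>8\rho-7$. Deleting a ball with $\rho<7/8$ also increases it. After finitely many such steps we have $7/8\le\rho_j<1+\sqrt2$ for all $j$.

Next we attach a parameter $a_j\in[\frac23,2]$ to each ball. Put
$$R(a)=\frac{1+a}2+e(a),\qquad e(a)=\begin{cases}\frac38(a-1)^2,&a\le1,\\[2pt] \frac23(a-1)^2,&a\ge1.\end{cases}$$
The function $R$ increases from $R(\frac23)=\frac78$ to $R(2)=\frac{13}6$. We define $a_j$ by $R(a_j)=\min(\rho_j,\frac{13}6)$. We claim that
$$\frac25\,\frac{(a-b)^2}{a+b}\le e(a)+e(b).$$
If $a\le1\le b$, then $a+b\ge\frac53$, and $(a-b)^2\le\frac{25}6(e(a)+e(b))$ by the Cauchy--Schwarz inequality. If $a$ and $b$ are on the same side of $1$, then $a+b\ge\frac43$ and $(a-b)^2\le\frac83(e(a)+e(b))$. This proves the claim. Consequently
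$$(r_j+r_k)^2=\tfrac12(\rho_j+\rho_k)^2\ge2(\rho_j+\rho_k-1)\ge a_j+a_k+\frac45\,\frac{(a_j-a_k)^2}{a_j+a_k},$$
so \eqref{k1} applies to the centers of any two distinct balls.

Let $x_j$ be the centers. Put $v(a)=4a/(1+a)^2$, $c_j=a_j^4v(a_j)$ and $S=\sum_j a_j^4v(a_j)^2$. Conditions \eqref{k1}--\eqref{k3} and Poisson summation give
$$S\ \ge\ \sum_{j,k}c_jc_k\sum_{\ell\in\Lambda}f_{a_j,a_k}(x_j-x_k+\ell)\ \ge\ \frac1{|\Lambda|}\sum_{j,k}c_jc_k\widehat f_{a_j,a_k}(0)\ \ge\ \frac{S^2}{|\Lambda|}.$$
The last step is the Cauchy--Schwarz inequality for the kernel $\widehat f_{a,b}(0)$, since $\widehat f_{a,1}(0)=v(a)$ and $\widehat f_{1,1}(0)=1$. Thus $S\le|\Lambda|$.

It remains to compare $S$ with \eqref{goal}. From $v(a)^2\ge1-(a-1)^2/(2a)$ we get
$$a^4v(a)^2\ge4a-3+(a-1)^2\big(3+2a+a^2-\tfrac12a^3\big).$$
The last bracket exceeds $3$ on $[\frac23,1]$ and is at least $\frac{11}2>\frac{16}3$ on $[1,2]$. Hence $a^4v(a)^2\ge8R(a)-7$, with equality only at $a=1$. Moreover, $2^4v(2)^2=\frac{1024}{81}>8(1+\sqrt2)-7$. So $a_j^4v(a_j)^2\ge8\rho_j-7$ for all $j$, and \eqref{goal} follows.

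Equality forces $\rho_j=1$ for every ball of the original packing. That packing is then the $E_8$-lattice packing, by the uniqueness of the densest periodic packing of congruent balls (\cite{V} and \cite[Section~8]{CE}).
\end{proof}

The idea behind Theorem~\ref{kernel} is as follows. The Fourier transform of Viazovska's function is $\sin^2(\pi\|\xi\|^2/2)$ times the Laplace transform of a positive function $\beta$. If we give the two sine factors different scales $a$ and $b$, we obtain a positive semidefinite kernel, but we introduce an error of order $(a-b)^2$ into the sign condition. We compensate by multiplying $\beta$ by a small power of the modular function $1-\lambda$. This preserves positive semidefiniteness, and it produces a term of the favorable sign which outweighs the error.

\section{Modular forms}
We work in the right half-plane and evaluate all modular forms at $iz$. Throughout,
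$$z=t+iy,\qquad p=e^{-\pi t},\qquad q=p^2,$$
so $p$ and $q$ are real. The fourth powers of the theta functions are
$$U=\Big(\sum_{n\in\mathbb Z}e^{-\pi n^2z}\Big)^4,\quad W(z)=U(z+i),\quad V=U-W=16e^{-\pi z}\Big(\sum_{n\ge0}e^{-\pi n(n+1)z}\Big)^4.$$
They satisfy $U(z)W(z)=W(2z)^2$. We also use
$$E_4=1+240\sum_{n\ge1}\sigma_3(n)e^{-2\pi nz},\quad D=\sum_{n\ge1}n\sigma_3(n)e^{-2\pi nz},\quad \Delta=e^{-2\pi z}\prod_{n\ge1}(1-e^{-2\pi nz})^{24}.$$

Put $\lambda=V/U$ and $\zeta=1-\lambda=W/U$. The following facts are classical. On the positive real axis $\lambda$ decreases from $1$ to $0$, and $\lambda(1)=\frac12$. We have
\begin{equation}\label{zeta}
\zeta(1/z)=\lambda(z),\qquad\lambda(z\pm i)=-\frac{\lambda(z)}{\zeta(z)},\qquad \log\zeta(z)=-16\sum_{k\ge1\text{ odd}}\operatorname{artanh}e^{-\pi kz}.
\end{equation}
We define powers of $\zeta$ by this branch of the logarithm. On the ideal triangle $0\le y\le1$, $|z-\frac i2|\ge\frac12$ we have $0\le\arg\zeta\le\pi$.

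We now recall the results of \cite[Sections~4 and~5]{V}. There is a radial Schwartz function $g$ on $\R^8$ with $g(0)=1$ and $g(x)\le0$ for $\|x\|^2\ge2$, such that
$$\widehat g(\xi)=\sin^2(\pi\|\xi\|^2/2)\int_0^\infty\beta(t)e^{-\pi\|\xi\|^2t}\,dt\quad(\xi\neq0),\qquad \beta(t)>0\text{ for }t>0.$$
In the notation of \cite{V}, $\beta=\frac{\pi}{2160}B$. We also put $\alpha=\frac\pi{2160}\phi_0-\frac1{60\pi}\psi_S$ and $\psi=\psi_I$. With Ramanujan's identity $E_2E_4-E_6=720D$, the formulas of \cite{V} read
\begin{gather}
\alpha=240\pi\frac{D^2}{\Delta}+\frac{32}{15\pi}\,\frac{V(2V^2+5UW)}{(UW)^2}=\frac{512}{3\pi}e^{-\pi z}+240\pi e^{-2\pi z}+\cdots,\label{alpha}\\
\beta(z)=-z^2\alpha(1/z+i),\label{beta0}\\
60\pi\beta=\psi-\frac{(E_4-120\pi zD)^2}{\Delta},\qquad\psi=128\Big(\frac{U+W}{V^2}+\frac{W-V}{U^2}\Big).\label{beta1}
\end{gather}
Formula \eqref{beta1} and the identity $\psi(z+i)=\psi(z)-\psi_S(z)$ from \cite{V} give
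\begin{equation}\label{shift}
\Re\beta(t+i)=\beta(t)+\alpha(t).
\end{equation}
Expanding \eqref{beta1}, we have
\begin{equation}\label{series}
\beta(z)=4z-\frac6\pi-\frac{256}{3\pi}e^{-\pi z}+\sum_{k\ge2}P_k(z)e^{-\pi kz},
\end{equation}
where $P_2=-240\pi z^2+1128z-\frac{54}\pi$ and $P_3=-\frac{626688}{60\pi}$. By the estimates for Fourier coefficients in \cite[Section~5]{V}, the coefficients of the polynomial $P_k$ are bounded in absolute value by those of $\frac{\pi}{1080}e^{2\pi\sqrt{2k}}(z+\frac6\pi)^2$.

The expansion \eqref{alpha} has nonnegative coefficients, because those of $D$, $1/\Delta$, $V$ and $1/(UW)$ do. Hence
\begin{equation}\label{mod}
|\beta(z)|\le|z|^2\alpha(\Re(1/z)).
\end{equation}
We have $\alpha(t)=O(e^{2\pi/t})$ as $t\to0$ by \cite{V}. At $t=\frac{24}{25}$ we have $q<0.002402$, $D<1.05q$, $\Delta>0.94q$, $V<0.792$ and $UW>0.96$. Substituting into \eqref{alpha}, and using that $\alpha(t)e^{\pi t}$ decreases, we get
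\begin{equation}\label{alphabound}
\alpha(\tfrac{24}{25})<5.7,\qquad\alpha(t)\le117p\quad\text{for }t\ge1.
\end{equation}

\section{Auxiliary functions with two scales}
For $a,b\in[\frac23,2]$ we put
$$\delta=\frac{|a-b|}{a+b}\le\frac12,\qquad\epsilon=\frac85\delta^2\le\frac25,\qquad w(z)=\beta(z)\,\zeta(z)^{\epsilon}.$$
We define $f_{a,b}$ by
\begin{equation}\label{def}
\widehat f_{a,b}(\xi)=\sin\frac{\pi au}2\,\sin\frac{\pi bu}2\int_0^\infty w(t)\,e^{-\pi(a+b)ut/2}\,dt,\qquad u=\|\xi\|^2.
\end{equation}

\begin{proposition}\label{psd}
The functions $f_{a,b}$ are Schwartz functions and satisfy \eqref{k2} and \eqref{k3}.
\end{proposition}
\begin{proof}
As $t\to\infty$ we have $w(t)=4t-\frac6\pi+O(te^{-\pi t})$. So \eqref{def} extends analytically across $u=0$, with value $4ab/(a+b)^2$ there. As $t\to0$ we have $w(t)=O(e^{-\pi/t})$, so \eqref{def} and all its derivatives decay rapidly as $u\to\infty$. Also $f_{a,a}(x)=a^{-4}g(x/\sqrt a)$. This proves \eqref{k3}.

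The kernel $1-\delta^2=4\int_0^\infty(ae^{-as})(be^{-bs})\,s\,ds$ is positive semidefinite. Since $0<\zeta(t)<1$, the Schur product theorem shows that the same is true of
$$\zeta(t)^\epsilon=\zeta(t)^{8/5}\exp\big(\tfrac85\,|\log\zeta(t)|\,(1-\delta^2)\big).$$
For fixed $u$ and $t$, the other factors in \eqref{def} form a positive semidefinite kernel of rank at most one. Integration over $t$ gives \eqref{k2}.
\end{proof}

The proof of \eqref{k1} will compare a gain $\Gamma$ with an error $M$, where
\begin{align*}
\Gamma(t)&=\beta(t)\big(\zeta(t)^{-\epsilon}-\zeta(t)^\epsilon\big)+\alpha(t)\,\zeta(t)^{-\epsilon}\big(1-\lambda(t)^\epsilon\big),\\
M(t)&=\int_0^\delta\big(\Im w(t+iy)-4y\big)\,dy.
\end{align*}
Clearly $\Gamma\ge0$. In the rest of this section we estimate these two functions.

\begin{proposition}\label{gain}
For $t\ge1$ we have $\Gamma(t)\ge\delta^2p\,(204.8\,t+33-3460\,p)$.
\end{proposition}
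\begin{proof}
The theta series give $U+W\ge2(1+24q)$, $V\le16p(1-q)^{-4}$ and $1/U\ge1-8p$. Hence $(2-\lambda)/\lambda=(U+W)/V\ge1/(8p)$, that is,
\begin{equation}\label{lam}
\lambda\le\frac{16p}{1+8p}.
\end{equation}
Since $(W-V)/U^2=(1-2\lambda)/U$ and $\lambda\le\frac12$, we also get
$$\psi\ge q^{-1}(1+24q)(1-8q)+128(1-2\lambda)(1-8p)\ge q^{-1}+143-5120p.$$
Put $\mu=120(\pi t-2)$, and note that $\mu^2q\le14400e^{-6}<36$ whenever $t\ge2/\pi$. For $t\ge1$ we have
$$0\le E_4-120\pi tD=1-\sum_{n\ge1}\sigma_3(n)(120\pi tn-240)q^n\le1-\mu q$$
and $1/\Delta\le q^{-1}+25$. So the term subtracted in \eqref{beta1} is at most $q^{-1}-2\mu+61$, and
$$\beta(t)\ge4t-2.12-27.2\,p.$$
By \eqref{zeta}, $\zeta^{-\epsilon}-\zeta^\epsilon\ge32\epsilon p=51.2\,\delta^2p$. Thus the first term of $\Gamma$ is at least $\delta^2p\,(204.8\,t-109-1400\,p)$.

Concavity, first in $\epsilon$ and then in $\lambda$ (using the tangent at $\lambda=\frac14$), gives
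$$1-\lambda^\epsilon\ge4\delta^2(1-\lambda^{2/5})\ge4\delta^2(0.655-0.92\lambda).$$
Moreover $\alpha\ge54.3\,p(1+8p)$ by \eqref{alpha}. Together with \eqref{lam}, this shows that the second term of $\Gamma$ is at least $\delta^2p\,(142-2060\,p)$.
\end{proof}

To bound $M$ we first estimate $w$ on the line $y=\frac12$, where the terms of \eqref{beta1} split explicitly into real and imaginary parts.

\begin{proposition}\label{line}
For $t\ge\frac12$ we have
$$\Im w(t+\tfrac i2)\le2+\min\Big\{2.37,\ \big(36+16\epsilon(4t-\tfrac32)\big)p\Big\}.$$
\end{proposition}
\begin{proof}
On this line $e^{-\pi z}=-ip$, so $W=\overline U$ and $|\zeta|=1$. If $\frac12\le t\le\frac23$, then \eqref{mod} and \eqref{alphabound} give $|w|\le\frac{25}{36}\alpha(\frac{24}{25})<4$. This suffices, since $36p>2$ in that range. From now on let $t\ge\frac23$, so that $q<0.01517$.

We begin with $\psi$. Write $W=|U|e^{i\vartheta}$. Then $|U|=(\sum_n q^{n^2})^4\ge1$ and $iV=2|U|\sin\vartheta\in(0,16p]$. Also
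$$2|U|\cos\vartheta=U+W=2(1-24q+24q^2-96q^3+\cdots)\ge2(1-24q)>0.$$
Since $(W-V)/U^2=(2e^{3i\vartheta}-e^{i\vartheta})/|U|$, we obtain
\begin{align}
\Im\psi&=\frac{128}{|U|}(5\sin\vartheta-8\sin^3\vartheta)\le\min\{195,\ 5120p\},\label{impsi}\\
\Re\psi&=-128\frac{U+W}{|V|^2}+\frac{128}{|U|}\cos\vartheta\,(1-8\sin^2\vartheta)\le-q^{-1}+152.\label{repsi}
\end{align}

Next write $D=-qd_1$, $\Delta=-qd_2$ and $Y=E_4+120\pi tqd_1$. These numbers are real, and
\begin{equation}\label{onl}
60\pi\beta=\psi+\frac{(Y+60\pi iqd_1)^2}{qd_2}.
\end{equation}
The series for $E_4-1$ and for $d_1=1-18q+84q^2-\cdots$ alternate and have decreasing terms. Also $d_2\ge((1+q)(1-q^2))^{24}\ge1$. It follows that
$$1-240q\le E_4\le1-240q+2160q^2,\quad1-18q\le d_1\le\frac1{1+18q},\quad\frac{d_1}{d_2}\le\frac1{1+42q}.$$
With $\mu=120(\pi t-2)$ as before, these bounds give
$$0<1-240q+80\pi q(1-18q)\le Y\le1+\mu q.$$
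The second term of \eqref{onl} therefore contributes to $\Im\beta$ the amount
$$\frac{2Yd_1}{d_2}\le\frac{2(1+\mu q)}{1+42q}\le2+240\,q\max(\pi t-2.35,0)\le2+\min\{120e^{-5.7},\ 240e^{-3.35}p\}.$$
Its real part is at most $(1+\mu q)^2/q\le q^{-1}+2\mu+36$. Combining this with \eqref{impsi} and \eqref{repsi}, we find
$$\Im\beta\le2+\min\{1.44,\ 36p\},\qquad\Re\beta\le4t-\tfrac32.$$

Finally, \eqref{zeta} shows that $\zeta^\epsilon=e^{i\chi}$ with $0\le\chi\le16\epsilon p<\frac\pi2$. So
$$\Im w=\Im\beta\,\cos\chi+\Re\beta\,\sin\chi\le2+\min\{1.44,\ 36p\}+16\epsilon(4t-\tfrac32)p.$$
The last term is at most $6.4\cdot\frac4\pi e^{-1-3\pi/8}<0.93$.
\end{proof}

\begin{proposition}\label{error}
Let $t_0=\sqrt{\delta(1-\delta)}$. Then
\begin{align}
M(t)&\le2.37\,\delta^2&&\text{for }t\ge t_0,\label{M1}\\
M(t)&\le\delta^2(102.4\,t+121)\,p/\pi&&\text{for }t\ge1,\label{M2}\\
M(t)&\ge0&&\text{for }t\ge\pi/2.\label{M3}
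\end{align}
\end{proposition}
\begin{proof}
Let $\Omega$ be the region $t>0$, $0<y<\frac12$, $|z-\frac i2|>\frac12$. The function $\Im w-4y$ is harmonic and bounded on $\Omega$, and it vanishes on the real axis. The circular part of the boundary consists of the points $z=1/(s-i)$ with $s\ge1$. There $w=-z^2\alpha(s)\zeta^\epsilon$ by \eqref{beta0}, and $0\le2\arg z+\epsilon\arg\zeta\le\pi$. So $\Im w\le0$ on this arc.

The harmonic functions $4.74\,y$ and
$$-\Im\Big[\big(36+16\epsilon(4z-\tfrac32)\big)e^{-\pi z}\Big]=36p\sin\pi y+16\epsilon p\big[(4t-\tfrac32)\sin\pi y-4y\cos\pi y\big]$$
are nonnegative on $\overline\Omega$, because $\pi y\cos\pi y\le\sin\pi y$. By Proposition~\ref{line} and the maximum principle, each of them majorizes $\Im w-4y$ on $\Omega$. For $t\ge t_0$ the segment from $t$ to $t+i\delta$ lies in $\overline\Omega$, so the first majorant gives \eqref{M1}. For $t\ge1$ the last square bracket is nonnegative, and we may extend its integral to $[0,\frac12]$. This gives
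$$M(t)\le\frac p\pi\Big(18\pi^2\delta^2+16\epsilon\big(4t-\tfrac72+\tfrac4\pi\big)\Big),$$
which implies \eqref{M2}.

Now let $t\ge\frac\pi2$ and $0\le y\le\frac12$, and denote the sum over $k\ge2$ in \eqref{series} by $Q$. We have
$$P_2'-2\pi P_2=480\pi^2(z-z_1)(z-z_2),\qquad z_1=1.656\ldots,\quad z_2=0.157\ldots.$$
Using the bound on $P_k$ for $k\ge4$, we find that the terms $k=2$, $k=3$ and $k\ge4$ contribute at most $26$, $2$ and $11$ to $|Q'|/p$. (Each of the three bounds is largest at $z=\frac\pi2+\frac i2$.) Thus $|Q'|\le40p$, and hence $|\Im Q|\le40py$ and $|Q|\le13p$. Since $\sin\pi y\ge2y$, the expansion \eqref{series} yields $\Im\beta\ge4y$ and $\Re\beta\ge4$.

In the same range \eqref{zeta} gives $|\log\zeta|\le17p$ and $\arg\zeta\ge31py$. Therefore $\Re\zeta^\epsilon\ge1-18\epsilon p$ and $\Im\zeta^\epsilon\ge29\epsilon py$. We conclude that
$$\Im w\ge4y(1-18\epsilon p)+116\epsilon py\ge4y,$$
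which proves \eqref{M3}.
\end{proof}

\section{Proof of Theorem \ref{kernel}}
By Proposition~\ref{psd}, only \eqref{k1} remains. The case $\delta=0$ is Viazovska's inequality, so we assume $\delta>0$. With $c=(a+b)/2$ we have $f_{a,b}(x)=c^{-4}F(x/\sqrt c)$, where
$$\widehat F(\xi)=\tfrac12(\cos\pi\delta u-\cos\pi u)\int_0^\infty w(t)e^{-\pi ut}dt.$$
The threshold in \eqref{k1} equals $c(2+\epsilon)$. By continuity it suffices to prove that $F(x)\le0$ for $\|x\|^2>2+\epsilon$.

Fix such an $x$ and put $G(z)=z^{-4}e^{-\pi\|x\|^2/z}$. Fourier inversion for Gaussians gives
$$2F(x)=J(\delta)-J(1),\qquad J(y)=\Re\int_0^\infty w(z)\,G(z-iy)\,dz.$$
On the positive axis, $G$ increases from $0$ up to the point $t_*=\pi\|x\|^2/4>\pi/2$ and decreases afterwards.

\medskip\noindent\emph{The contour.}
Let $0<y\le1$. We deform the path of integration as follows. It runs from $0$ along the arc $z=1/(s-i)$ until it reaches height $y$, which happens at $s=s_y:=\sqrt{(1-y)/y}$. Then it continues horizontally to infinity.

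For $y=1$ the new path passes through the cusp $i$, as in \cite{V}. This is legitimate. Indeed, between the arc and the line we have $1/(z-i)=s'+i\eta$ with $0\le\eta\le1$. By \eqref{zeta} and \eqref{mod}, the integrand is $O(s'^4e^{\pi(2+\epsilon-\|x\|^2)s'})$ as $s'\to\infty$.

Put $A=(1-y)^2+y^2s^2$. On the arc we have $|z-iy|^2=A/(1+s^2)$ and $\Re\frac1{z-iy}=s/A$. By \eqref{zeta} and \eqref{beta0} we obtain
\begin{equation}\label{contour}
\Big|J(y)-\int_{\sqrt{y(1-y)}}^\infty\Re w(t+iy)\,G(t)\,dt\Big|\le\int_{s_y}^\infty\alpha(s)\Big(\frac{\lambda(s)}{\zeta(s)}\Big)^{\epsilon}\,\frac{A^2}{s^4}\,G\Big(\frac As\Big)\,ds.
\end{equation}

\medskip\noindent\emph{A lower bound for $J(1)$.}
For $y=1$ we have $A=s^2$. Also $\Re w(t+i)=(\beta(t)+\alpha(t))\zeta(t)^{-\epsilon}$ by \eqref{zeta} and \eqref{shift}. So \eqref{contour} gives
$$J(1)\ge\int_0^\infty wG\,dt+\int_0^\infty\Gamma G\,dt.$$
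Define the nonincreasing function $\kappa$ by $\kappa(r)=1$ for $r\le1$ and $\kappa(r)=r^{-4}e^{4-4/r}$ for $r\ge1$. Then
$$G(s)=\kappa(s/t_*)\int_0^{\min(s,t_*)}G'(t)\,dt.$$
Exchanging the order of integration, and using $t_*\ge\max(t,\pi/2)$, we get
\begin{equation}\label{lower}
J(1)\ge\int_0^\infty wG\,dt+\delta^2\int_0^{t_*}N G'\,dt,\qquad N(t)=\frac1{\delta^2}\int_t^\infty\Gamma(s)\,\kappa\Big(\frac s{\max(t,\pi/2)}\Big)ds.
\end{equation}

\medskip\noindent\emph{An upper bound for $J(\delta)$.}
For $y=\delta$ and $s\ge s_\delta\ge1$ we have $\lambda(s)\le\zeta(s)$ and $A\le\delta s^2$. We also have $A\le(1+s^2)/4$, because $A$ increases in $y$ on $[1/(1+s^2),\frac12]$. Hence
$$G(A/s)\le G(\tfrac58)\le(\tfrac85)^4e^{-6\pi/5}\,G(1)\ \ \text{ if }s\le2,\qquad G(A/s)\le\int_0^{\min(s/2,t_*)}G'\,dt\ \ \text{ if }s\ge2.$$
By \eqref{alphabound}, the right-hand side of \eqref{contour} is therefore at most
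\begin{equation}\label{arc}
0.25\,\delta^2\int_0^1G'\,dt+\frac{117}\pi\,\delta^2\int_0^{t_*}e^{-2\pi\max(t,1)}G'(t)\,dt.
\end{equation}
The Cauchy--Riemann equations give $\Re w(t+i\delta)=w(t)-M'(t)$. Integrating by parts, and using $w(t)>0$ and \eqref{M3}, we find
$$\int_{t_0}^\infty\Re w(t+i\delta)\,G(t)\,dt\le\int_0^\infty wG\,dt+M(t_0)\int_0^{t_0}G'\,dt+\int_{t_0}^{t_*}MG'\,dt.$$
We add \eqref{arc} and apply \eqref{M1} and \eqref{M2}. The result is
\begin{equation}\label{upper}
J(\delta)\le\int_0^\infty wG\,dt+\delta^2\int_0^{t_*}HG'\,dt,\qquad
H(t)=\begin{cases}2.7,&t\le1,\\2.45,&1<t\le1.1,\\(102.4\,t+125)\,p/\pi,&t>1.1.\end{cases}
\end{equation}

\medskip\noindent\emph{Comparison.}
Since $G'\ge0$ on $(0,t_*)$, it remains to check that $N\ge H$. For $r\ge1$ we have $\kappa'(r)\ge-4(r-1)$, so $1-\kappa(r)\le2(r-1)^2$. For $T\ge\frac\pi2$ this gives
$$\int_T^\infty(204.8\,s+33)e^{-\pi s}\big(1-\kappa(s/T)\big)ds\le\frac{4\big(204.8(T+\frac3\pi)+33\big)}{\pi^3T^2}\,e^{-\pi T}\le\frac{91}\pi e^{-\pi T}.$$
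By Proposition~\ref{gain} we obtain, for $t\ge1$,
$$N(t)\ge\frac p\pi\Big(204.8\,t+98-1730\,p-91\min\{1,\ e^{\pi t-\pi^2/2}\}\Big).$$
In particular $N(1)>2.9$ and $N(1.1)>2.48$. As $N$ is nonincreasing on $(0,\frac\pi2]$, this settles the range $t\le1.1$. For $t\ge1.1$ it is enough to show that
$$102.4\,t-27-1730\,e^{-\pi t}-91\min\{1,\ e^{\pi t-\pi^2/2}\}\ge0.$$
The left-hand side exceeds $10$ at $t=1.1$ and exceeds $30$ at $t=\frac\pi2$. It is concave between these points and increasing beyond $\frac\pi2$. Thus $N\ge H$, and \eqref{lower} and \eqref{upper} give $J(\delta)\le J(1)$. Theorems~\ref{kernel} and~\ref{main} are proved.\qed

\section{Proof of Theorem \ref{trees}}
Spanning trees and matchings are dual to systems of nested ``moats'' around the points, a picture due to J\"unger and Pulleyblank \cite{JP}. We show that moats can be exchanged for balls without loss. A family of sets is \emph{laminar} if any two of its members are disjoint or nested.

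\begin{proposition}\label{moats}
Let $X\subset[0,1]^8$ have $n$ points, and let $\mathcal L$ be a laminar family of nonempty subsets of $X$ with weights $y_S\ge0$. Suppose that for all distinct $x,x'\in X$
$$\sum_{S:\ |S\cap\{x,x'\}|=1}y_S\le\|x-x'\|\qquad\text{and}\qquad\sum_{S\ni x}y_S\le\eta.$$
Then $\sum_Sy_S\le(1+2\eta)\,n^{7/8}/\sqrt2$.
\end{proposition}
\begin{proof}
We allow balls of radius $0$, and we call two sets non-overlapping if their intersection has measure zero. A \emph{piece of size $\sigma$} is a finite union $K$ of closed balls which lies in a ball of radius $\sigma$, together with a packing inside $K$ whose radii have sum $\sigma$. A single point, carrying one ball of radius $0$, is a piece of size $0$. We use two operations, neither of which changes the number of packed balls.

\emph{Merging.} The union of two non-overlapping pieces that touch is a piece whose size is the sum of their sizes. Indeed, two intersecting balls of radii $\sigma$ and $\sigma'$ lie in a ball of radius $\sigma+\sigma'$.

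\emph{Growing.} The closed $h$-neighborhood of a piece of size $\sigma$ is a piece of size $\sigma+h$. For $\sigma=0$ this is clear. For $\sigma>0$ we dilate the packing by the factor $1+h/\sigma$ about the center of the enclosing ball. This moves each point by at most $h$.

Given finitely many non-overlapping pieces, we merge those that touch, grow all of them until two touch again, and repeat. This shows that the closed $h$-neighborhood of their union is a union of non-overlapping pieces whose total size is larger by at least $h$.

We may assume that $\mathcal L$ contains $X$ and all singletons, by adding them with weight $0$. For $S\in\mathcal L$ let $K_S$ be the union of the closed balls with centers $x\in S$ and radii $\sum_{x\in T\subseteq S}y_T$. If $S_1,\dots,S_k$ are the maximal members of $\mathcal L$ properly contained in $S$, then the sets $K_{S_j}$ are non-overlapping by the first hypothesis, and $K_S$ is the $y_S$-neighborhood of their union. By induction, $K_S$ is a union of non-overlapping pieces with $|S|$ packed balls and total size at least $\sum_{T\subseteq S}y_T$. Since $K_X\subset[-\eta,1+\eta]^8$, the claim follows from Theorem~\ref{main}.
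\end{proof}

The lower bounds in Theorem~\ref{trees} follow by taking $n$ points of a scaled copy of $E_8$ with minimal distance $(\sqrt2-o(1))n^{-1/8}$. For the upper bounds, let $X\subset[0,1]^8$ have $n$ points. Fix $\eta>0$, and let $C_\eta$ be the largest number of points in the cube with mutual distances at least $\eta$.

Consider the graph joining points of $X$ at distance at most $t$, and let $k(t)$ be its number of components. By Kruskal's algorithm, a minimum spanning tree has length $\int_0^{\sqrt8}(k(t)-1)\,dt$. Let $y_S$ be half the measure of the set of $t\in[0,2\eta]$ for which $S$ is a component. These weights satisfy the hypotheses of Proposition~\ref{moats}, and $2\sum y_S=\int_0^{2\eta}k(t)\,dt$. Since $k(t)\le C_\eta$ for $t\ge2\eta$, we get
$$T_n\le\sqrt2\,(1+2\eta)\,n^{7/8}+\sqrt8\,C_\eta.$$

Now let $n$ be even, and take a minimum perfect matching for the metric $d(x,x')=\min(\|x-x'\|,\eta)$. We apply the theorem of Edmonds and Johnson \cite{EJ}; see also \cite[Chapter~29]{Sch}. It says that the $d$-length of this matching equals $\sum y_S$ for some weights $y_S\ge0$ on a cross-free family of odd subsets of $X$, such that the sets separating $x$ from $x'$ have total weight at most $d(x,x')$. Fix $x_0\in X$ and replace each set containing $x_0$ by its complement. The family becomes laminar, and $\sum_{S\ni x}y_S\le d(x,x_0)\le\eta$. So Proposition~\ref{moats} bounds the $d$-length of the matching.

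Endpoints of two different matching edges of length at least $\eta$ are at distance at least $\eta$, since otherwise an exchange would decrease the $d$-length. Hence there are at most $C_\eta$ such edges, and
$$M_n\le\tfrac1{\sqrt2}(1+2\eta)\,n^{7/8}+\sqrt8\,C_\eta.$$
Letting $n\to\infty$ and then $\eta\to0$ completes the proof.\qed

\begin{thebibliography}{99}
\bibitem{BG} M. Bockhaus, A. Glazyrin, \emph{New upper bounds for average kissing numbers}, arXiv:2610.36675.
\bibitem{BRR} K. J. B\"or\"oczky, D. Radchenko, J. P. G. Ramos, \emph{A quantitative stability result for the sphere packing problem in dimensions 8 and 24}, arXiv:2303.07908.
\bibitem{CCV} A. Cohen, H. Cohn, M. Viazovska, \emph{The stealthiest particle configurations in 8 and 24 dimensions}, arXiv:2609.03121.
\bibitem{CE} H. Cohn, N. Elkies, \emph{New upper bounds on sphere packings I}, Ann. of Math. 157 (2003), 689--714.
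\bibitem{CKMRV1} H. Cohn, A. Kumar, S. D. Miller, D. Radchenko, M. Viazovska, \emph{The sphere packing problem in dimension 24}, Ann. of Math. 185 (2017), 1017--1033.
\bibitem{CKMRV2} H. Cohn, A. Kumar, S. D. Miller, D. Radchenko, M. Viazovska, \emph{Universal optimality of the $E_8$ and Leech lattices and interpolation formulas}, Ann. of Math. 196 (2022), 983--1082.
\bibitem{EJ} J. Edmonds, E. L. Johnson, \emph{Matching, Euler tours and the Chinese postman}, Math. Programming 5 (1973), 88--124.
\bibitem{FT} L. Fejes T\'oth, \emph{Lagerungen in der Ebene, auf der Kugel und im Raum}, Springer, 1953.
\bibitem{Few} L. Few, \emph{The shortest path and the shortest road through $n$ points}, Mathematika 2 (1955), 141--144.
\bibitem{JP} M. J\"unger, W. R. Pulleyblank, \emph{Geometric duality and combinatorial optimization}, Jahrbuch \"Uberblicke Mathematik, Vieweg, 1993.
\bibitem{LOV} D. de Laat, F. M. de Oliveira Filho, F. Vallentin, \emph{Upper bounds for packings of spheres of several radii}, Forum Math. Sigma 2 (2014), e23.
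\bibitem{Sch} A. Schrijver, \emph{Combinatorial Optimization: Polyhedra and Efficiency}, Springer, 2003.
\bibitem{SS} J. M. Steele, T. L. Snyder, \emph{Worst-case growth rates of some classical problems of combinatorial optimization}, SIAM J. Comput. 18 (1989), 278--287.
\bibitem{SRP} K. J. Supowit, E. M. Reingold, D. A. Plaisted, \emph{The travelling salesman problem and minimum matching in the unit square}, SIAM J. Comput. 12 (1983), 144--156.
\bibitem{V} M. Viazovska, \emph{The sphere packing problem in dimension 8}, Ann. of Math. 185 (2017), 991--1015.
\end{thebibliography}
\end{document}
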